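\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{enumitem}
\usepackage[colorlinks,linkcolor=blue]{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\one}{\mathbf 1}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\begin{document}

\title{Tur\'an's theorem for large cliques in uniformly dense $k$-uniform hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Uniform Tur\'an density, Complete hypergraph, Palette, Local lemma}

\begin{abstract}
Reiher, R\"odl and Schacht introduced the uniform Tur\'an density $\pi_{k-2}(F)$ of a $k$-graph $F$, which for $k=2$ is the usual Tur\'an density. They extended Mantel's theorem to every uniformity, and suggested that $\pi_{k-2}$ should have a theory resembling the classical one for graphs. The first requirement of such a theory is an analogue of Tur\'an's theorem, but for $k\ge4$ no non-trivial clique had a known density.

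In this paper we prove that
$\pi_{k-2}(K^{(k)}_t)=\frac{t-k}{t-k+1}$ for every $k\ge3$ and all sufficiently large $t$. We also show that every $k$-graph $F$ of maximum codegree $\Delta$ satisfies $\pi_{k-2}(F)\le1-(1-o(1))/\Delta$, where the constant $1$ is best possible. Both results rest on a local lemma for events indexed by the edges of a linear hypergraph, in which only the pairs of values that almost force an event count towards the threshold.
\end{abstract}

\maketitle

\section{Introduction}
Throughout, $[\ell]=\{1,\dots,\ell\}$, and a \emph{$k$-graph} is a hypergraph whose edges all have $k$ vertices. The complete $k$-graph on $t$ vertices is $K^{(k)}_t$. The \emph{maximum codegree} of a $k$-graph is the largest number of edges through a set of $k-1$ vertices. A $k$-graph is \emph{linear} if any two edges share at most one vertex. Constants in a hierarchy $a\ll b\ll c$ are chosen from right to left, each sufficiently small in terms of those already chosen.

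\subsection{Tur\'an problems in hypergraphs}
The \emph{Tur\'an density} $\pi(F)$ of a $k$-graph $F$ is the limit, as $n\to\infty$, of the largest edge density of an $F$-free $k$-graph on $n$ vertices. Extremal graph theory grew out of Tur\'an's theorem~\cite{Turan}, which gives
\begin{equation}\label{eq:turan}
\pi(K^{(2)}_t)=\frac{t-2}{t-1}.
\end{equation}
In contrast, $\pi(K^{(k)}_t)$ is unknown for every pair $t>k\ge3$; see the survey~\cite{Keevash}. The best constructions have large independent sets, and this led Erd\H os and S\'os~\cite{ES} to ask what happens when the edges of the host hypergraph must be spread evenly.

\subsection{Tur\'an problems in uniformly dense hypergraphs}
Reiher, R\"odl and Schacht~\cite{RRS-Mantel} formulated this question for all uniformities. For a $j$-graph $G$, let $\mathcal K_k(G)$ be the family of $k$-sets that span cliques in $G$.

\begin{definition}
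A $k$-graph $H=(V,E)$ is \emph{$(d,\eta,j)$-dense} if
$|\mathcal K_k(G)\cap E|\ge d|\mathcal K_k(G)|-\eta|V|^k$
for every $j$-graph $G$ on $V$. The \emph{uniform Tur\'an density} $\pi_j(F)$ is the supremum of all $d\in[0,1]$ such that, for each $\eta>0$, there are arbitrarily large $F$-free $(d,\eta,j)$-dense $k$-graphs.
\end{definition}

\begin{problem}[{\cite[Problem 1.7]{RRS-Mantel}}]\label{prob}
Find $\pi_j(F)$ for every $k$-graph $F$ and $0\le j\le k-2$.
\end{problem}

As observed in~\cite{RRS-Mantel}, for cliques and $j\le k-3$ this is at least as hard as Tur\'an's problem for $3$-graphs. This leaves $j=k-2$, where Reiher, R\"odl and Schacht~\cite{RRS-zero} expected a theory similar to that for graphs.

Several parts of this theory are in place. Mantel's theorem extends to every $k$: the $k$-graph with three edges on $k+1$ vertices has density $2^{1-k}$~\cite{RRS-Mantel} (see~\cite{GKV,RRS-K4} for $k=3$). The $k$-graphs of density zero were described in~\cite{RRS-zero}. The least positive density is $k^{-k}$, by Garbe, Kr\'al' and Lamaison~\cite{GKL} for $k=3$ and by Lin, Wang and Zhou~\cite{LWZ} in general. The paper~\cite{LWZ} also gives general methods for bounding $\pi_{k-2}$ from both sides. Building on these and on Lamaison's theorem for $3$-graphs~\cite{Lamaison}, Lin, Sun, Wang and Zhou~\cite{LSWZ} proved that random colorings of $(k-1)$-sets, known as palette constructions, determine $\pi_{k-2}$.

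Cliques have resisted these methods. R\"odl's construction~\cite{Rodl} from 1986 works in every uniformity and gives
\begin{equation}\label{eq:rodl}
\pi_{k-2}(K^{(k)}_t)\ge\frac{t-k}{t-k+1}.
\end{equation}
Equality for the tetrahedron $K^{(3)}_4$ was proved only recently, by Kielak, Kr\'al', Lamaison, Liu, Shu and Wu~\cite{KKLLSW} and by Buci\'c~\cite{Bucic}. To our knowledge, $\pi_{k-2}(K^{(k)}_t)$ has not been determined for any pair $t>k\ge4$.

\subsection{Our results}
Our main result solves Problem~\ref{prob} for $j=k-2$ and all large cliques. It extends~\eqref{eq:turan} to every uniformity.

\begin{theorem}\label{thm:main}
For every $k\ge3$ there is $t_0$ such that all $t\ge t_0$ satisfy
\[
\pi_{k-2}(K^{(k)}_t)=\frac{t-k}{t-k+1}.
\]
\end{theorem}

A graph of maximum degree $\Delta$ has Tur\'an density at most $1-1/\Delta$, because it is $(\Delta+1)$-colorable. This bound also survives, asymptotically, for arbitrary $k$-graphs. The same proof gives a statement about the ordinary Tur\'an density.

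\begin{theorem}\label{thm:degree}
For all $k\ge3$ and $\gamma>0$, the following holds when $\Delta$ is sufficiently large.
\begin{enumerate}[label={\rm(\roman*)}]
\item Every $k$-graph $F$ of maximum codegree at most $\Delta$ has $\pi_{k-2}(F)\le1-(1-\gamma)/\Delta$.
\item Every linear $k$-graph $L$ of maximum degree at most $\Delta$ has $\pi(L)\le1-(k/2-\gamma)/\Delta$.
\end{enumerate}
\end{theorem}

The constant $1$ in (i) is optimal by~\eqref{eq:rodl}. The constant $k/2$ in (ii) is optimal too. Indeed, a Steiner system $S(2,k,n)$ has degree $(n-1)/(k-1)$ and is not contained in any blow-up of $K^{(k)}_{n-1}$, so its Tur\'an density is $1-(1+o(1))\binom k2/n$. This covers the projective geometries of large dimension over a fixed field, studied in~\cite{Keevash-PG}.

Both theorems are derived from the next result. The point is that $K$ may be any constant. So the events at a vertex may have large total probability, as long as little of it comes from pairs of values that almost force an event.

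\begin{theorem}\label{thm:local}
Let $k\ge3$, $K\ge1$ and $0<\eps\le1/2$, and let $\Delta$ be sufficiently large. Let $L$ be a linear $k$-graph of maximum degree at most $\Delta$. Let $(x_v)_{v\in V(L)}$ be independent random variables with finite ranges, and for each edge $e$ let $B_e$ be an event determined by $(x_v)_{v\in e}$. Put
\[
h_{uv}=\PP\bigl(\PP(B_e\mid x_u,x_v)>1-\eps\bigr)
\]
if $u,v$ are distinct vertices of an edge $e$, and $h_{uv}=0$ otherwise. Suppose that
\begin{enumerate}[label={\rm({\bfseries A\arabic*})}]
\item\label{A1} $\PP(B_e\mid x_v)\le K/\Delta$ whenever $v\in e$;
\item\label{A2} there are weights $\omega_v\in[1,K]$ with $\sum_uh_{uv}\omega_u\le(1-\eps)\omega_v$ for every $v$.
\end{enumerate}
Then with positive probability none of the events $B_e$ occurs.
\end{theorem}

For constraints on pairs and equal weights, the corresponding statement is a theorem on independent transversals due to Glock and Sudakov~\cite{GS} and to Kang and Kelly~\cite{KK}, which extends work of Loh and Sudakov~\cite{LS}. That locally sparse constraints can be satisfied far beyond the range of the local lemma goes back to Ajtai, Koml\'os, Pintz, Spencer and Szemer\'edi~\cite{AKPSS}; see~\cite{DP,GJKKL} for recent general forms. Those results need small codegrees, which a palette need not have. Theorem~\ref{thm:local} allows $\PP(B_e\mid x_u,x_v)$ to be as large as $1-\eps$ at no cost, and assumes nothing about larger sets of variables.

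\subsection*{Organization}
In Section~\ref{sec:deduce} we deduce Theorems~\ref{thm:main} and~\ref{thm:degree} from Theorem~\ref{thm:local} and an embedding lemma for palettes resembling R\"odl's. Section~\ref{sec:LLL} contains the probabilistic tools. We prove Theorem~\ref{thm:local} in Section~\ref{sec:local} and the embedding lemma in Section~\ref{sec:extremal}. The last section discusses what remains open.

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:degree}}\label{sec:deduce}

We call $(k-1)$-sets of vertices \emph{faces}. If $e=\{v_1<\dots<v_k\}$ is an edge of an ordered $k$-graph, then $e\setminus\{v_j\}$ is its \emph{$j$th face}. Thus a coloring of the faces with colors from a finite set $C$ gives each edge a tuple in $C^k$. We say that $F$ \emph{avoids} $B\subseteq C^k$ if, for some ordering of $V(F)$ and some coloring of the faces, no edge has its tuple in $B$. The complement of $B$ is what is usually called a palette.

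\begin{theorem}[{\cite[Theorem 1.4]{LSWZ}}]\label{thm:palette}
For every $k$-graph $F$ with $k\ge3$, the density $\pi_{k-2}(F)$ is the supremum of $1-|B|/|C|^k$ over all finite sets $C$ and all $B\subseteq C^k$ that $F$ does not avoid.
\end{theorem}

Given $B$ and a probability measure $\mu$ on $C$, let $(c_1,\dots,c_k)$ have law $\mu^k$. For $0<\eps\le1/2$ and $i\ne j$ put
\[
p=\mu^k(B),\qquad h_{ij}=\PP\bigl(\PP(B\mid c_i,c_j)>1-\eps\bigr).
\]
We always choose $\mu$ to minimize $p$, and discard the colors of measure zero.

\begin{lemma}\label{lem:lagrange}
We have $p\le|B|/|C|^k$ for the original sets $B$ and $C$. Moreover, $\PP(B\mid c_i)\le kp$ for all $i$, and $\sum_{i<j}h_{ij}\le p/(1-\eps)+O_k(p^2)$.
\end{lemma}

\begin{proof}
The first assertion follows by comparison with the uniform measure. At a minimum, the partial derivatives $\sum_i\PP(B\mid c_i=c)$ agree for all $c$ in the support. Their mean is $kp$, which gives the second assertion. Let $H_{ij}$ be the event defining $h_{ij}$. Then $\PP(H_{ij}\mid c_i)\le2kp$, so two different such events occur together with probability at most $(2kp)^2$. Since $\PP(B\cap H_{ij})\ge(1-\eps)h_{ij}$, inclusion--exclusion gives the last assertion.
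\end{proof}

For an ordered $k$-graph $F$, let $L(F)$ be the $k$-graph whose vertices are the faces, with one edge formed by the $k$ faces of each edge of $F$. It is linear, and its maximum degree is the maximum codegree of $F$. We give the faces independent colors of law $\mu$, and let $B_e$ be the event that the tuple of $e$ lies in $B$.

\begin{proof}[Proof of Theorem~\ref{thm:degree}]
Let $1/\Delta\ll\eps\ll\gamma,1/k$. For (i), suppose that $|B|\le(1-\gamma)|C|^k/\Delta$. By Lemma~\ref{lem:lagrange}, condition~\ref{A1} holds for $L(F)$ with $K=k$, and
$\sum_uh_{uv}\le\Delta\sum_{i<j}h_{ij}\le1-\eps$.
So $F$ avoids $B$ by Theorem~\ref{thm:local}, and Theorem~\ref{thm:palette} gives (i).

For (ii), let $H$ be a $k$-graph on $C$ and let $B$ consist of the tuples that do not list an edge of $H$. Suppose that $|B|\le(k/2-\gamma)|C|^k/\Delta$. By symmetry all $h_{ij}$ are equal. If the vertices of $L$ get independent images of law $\mu$, then
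$\sum_uh_{uv}\le(k-1)\Delta h_{12}\le1-\eps$ by Lemma~\ref{lem:lagrange}. Hence there is a homomorphism from $L$ to $H$. This proves (ii), because forbidding all homomorphic images of $L$ does not change its Tur\'an density (see~\cite{Keevash}).
\end{proof}

For the exact result we need the following lemma, whose proof is postponed to Section~\ref{sec:extremal}.

\begin{lemma}\label{lem:extremal}
Let $1/t\ll\delta\ll1/k$, $0<\eps\le\delta$ and $\Delta=t-k+1$. If $p<1/\Delta$ and $h_{i,i+1}\ge(1-\delta)/\Delta$ for some $i\in[k-1]$, then $K^{(k)}_t$ avoids $B$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $1/t\ll\eps\ll\delta\ll1/k$ and $\Delta=t-k+1$, and identify the ordered vertex set with $[t]$. For the lower bound take $C=[\Delta]$ and $B=\{c:c_{k-1}=c_k\}$. To avoid $B$, the $\Delta+1$ faces containing $[k-2]$ would need distinct colors. So $\pi_{k-2}(K^{(k)}_t)\ge1-1/\Delta$.

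For the upper bound we show that $K^{(k)}_t$ avoids every $B$ with $|B|<|C|^k/\Delta$. By Lemma~\ref{lem:extremal} we may assume that $\Delta h_{i,i+1}\le1-\delta$ for all $i$. Put $H_i=\Delta\sum_{j\ne i}h_{ij}$ and $\Lambda=1+2\eps$. Lemma~\ref{lem:lagrange} gives $\Delta\sum_{i<j}h_{ij}\le\Lambda$, and hence
\begin{equation}\label{eq:Hi}
H_i\le\Lambda,\qquad H_i+H_{i+1}\le2\Lambda-\delta.
\end{equation}
A face $S$ cuts $[t]\setminus S$ into $k$ gaps, of sizes $g_1,\dots,g_k$ with sum $\Delta$. If $w$ lies in the $i$th gap, then $S$ is the $i$th face of $S\cup\{w\}$. Therefore
\[
\ell(S):=\sum_{S'}h_{SS'}=\frac1\Delta\sum_ig_iH_i\le\Lambda .
\]
Suppose that $w$ splits its gap into parts of sizes $x$ and $g_i-1-x$. Every other face $S'$ of $S\cup\{w\}$ contains $w$, so it has two consecutive gaps of at least these sizes. By~\eqref{eq:Hi},
$\ell(S')\le\Lambda-\delta\min(x,g_i-1-x)/\Delta$. The sum of these minima over all $w$ is at least $\sum_ig_i(g_i-2)/4\ge\Delta^2/(4k)-\Delta/2$. Thus
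\[
\sum_{S'}h_{SS'}\ell(S')\le\Lambda\Bigl(\Lambda-\frac{\delta}{4k}+\frac{\delta}{2\Delta}\Bigr)\le1-\frac{\delta}{5k}.
\]
The weights $\omega_S=1+\ell(S)\in[1,3]$ now satisfy $\sum_{S'}h_{SS'}\omega_{S'}\le\omega_S-\delta/(5k)\le(1-\eps)\omega_S$. Theorem~\ref{thm:local}, applied to $L(K^{(k)}_t)$ with $K=k$, completes the proof.
\end{proof}

\section{The local lemma}\label{sec:LLL}

We need a form of the local lemma that combines the counting argument of Rosenfeld~\cite{Rosenfeld} and Wanless and Wood~\cite{WW} with the treatment of random injections in~\cite{ESp,LuSz}.

Consider finitely many independent random objects. Each is either a random variable with finite range or a uniformly random injection between two finite sets. The \emph{sites} are the variables and the elements of the domains and codomains, where different injections have disjoint sets of sites. An \emph{assignment} $A$ prescribes the values of some variables and the images of some domain elements. We regard $A$ as an event, and write $s(A)$ for the set of sites it mentions.

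\begin{lemma}\label{lem:LLL}
Let $\mathcal F$ be a family of nonempty assignments, and let $\zeta_u\in(0,1]$ for each site $u$. Put $\|A\|=\PP(A)\prod_{u\in s(A)}(1+\zeta_u)$. Suppose that for each site $u$ there are coefficients $c_u(A)\ge0$, indexed by all assignments, such that $\sum_Ac_u(A)\|A\|\le\zeta_u/2$, and $\sum_Ac_u(A)\one_A\ge1$ whenever a member of $\mathcal F$ mentioning $u$ occurs. Then with positive probability no member of $\mathcal F$ occurs.
\end{lemma}

\begin{proof}
For $\mathcal G\subseteq\mathcal F$, let $N_{\mathcal G}$ be the event that no member of $\mathcal G$ occurs. We prove by induction on $|\mathcal G|$ that $\PP(N_{\mathcal G})>0$ and $\PP(A\mid N_{\mathcal G})\le\|A\|$ for all $A$. Let $\mathcal H\subseteq\mathcal G$, and obtain $\mathcal H'$ from $\mathcal H$ by deleting the members that mention $u$. Either $\mathcal H'=\mathcal H$ or induction applies to $\mathcal H'$. In both cases
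\[
\PP(N_{\mathcal H})\ge(1-\zeta_u/2)\PP(N_{\mathcal H'})\ge\PP(N_{\mathcal H'})/(1+\zeta_u).
\]
This gives positivity. Apply it to the sites of $A$ in turn. It then remains to show that $\PP(A\mid N_{\mathcal G_0})\le\PP(A)$ when no member of $\mathcal G_0$ mentions a site of $A$.

Let $A'$ be any other possible assignment to the same variables and domain elements. In each codomain, take a permutation that sends the images prescribed by $A$ to those prescribed by $A'$ and fixes every element that is neither. Composing with these permutations, and changing the values of the variables, turns the law given $A$ into the law given $A'$. Every newly created pair of an element and its image mentions a site of $A$. Hence $\PP(N_{\mathcal G_0}\mid A)\le\PP(N_{\mathcal G_0}\mid A')$, and we average over $A'$.
\end{proof}

To \emph{forbid} an event determined by some sites is to put the corresponding assignments into $\mathcal F$. A \emph{quota} is a sum $Y=\sum_jY_j$ of nonnegative terms, each a function of at most $k$ of the variables. Different terms use disjoint sets of variables, except that all of them may use one common variable. We write $\overline Y$ for the expectation of $Y$ given this common variable, or for $\EE Y$ if there is none.

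\begin{lemma}\label{lem:quota}
Let $b\ll\zeta\ll\gamma,1/K,1/k$. Consider a family $\mathcal F$ of nonempty assignments, and a family of quotas with terms at most $b$ and $\overline Y\le K$. Let $\zeta_u\in\{\zeta,1\}$ for each site, with $\zeta_u=\zeta$ for the variables used by quotas. Suppose that for every site $u$,
\[
\sum_{A\in\mathcal F:\,u\in s(A)}2^{|s(A)|}\PP(A)\le\zeta_u/4
\qquad\text{and}\qquad
\sum_{\text{terms $Y_j$ using }u}\PP(Y_j>0)\le b^{-K}.
\]
Then with positive probability no member of $\mathcal F$ occurs and every quota satisfies $Y\le\overline Y+\gamma$.
\end{lemma}

\begin{proof}
For every set of terms of a quota, also forbid that they are all positive with sum exceeding $\overline Y+\gamma$. Let $s=\lfloor b^{-1/2}\rfloor$. If such an event involving $u$ occurs, then some term $Y_j$ using $u$ satisfies
\[
\one_{Y_j>0}\sum Y_{j_1}\cdots Y_{j_s}\big/(\overline Y+\gamma/2)^s\ge1,
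\]
where the sum is over sequences of distinct indices other than $j$. The left side is a nonnegative combination of assignments with at most $k(s+1)$ sites. Its expectation is at most $\PP(Y_j>0)(1+\gamma/2K)^{-s}$. Since $b^{-K}(1+\zeta)^{k(s+1)}(1+\gamma/2K)^{-s}\le\zeta/4$, Lemma~\ref{lem:LLL} applies.
\end{proof}

In all our applications the second sum in Lemma~\ref{lem:quota} is plainly at most $b^{-O(k)}$, and we do not check it each time.

We also record a greedy bound. Suppose that a weighted family of sets of size at most $k$ has total weight at least $Y$, and each element lies in members of total weight at most $D$. Let $X$ be a set of at most $2k$ elements, and suppose that $Y\ge k(s+2)D$. Then the sequences of $s$ pairwise disjoint members avoiding $X$, each weighted by the product of its weights, have total weight at least
\begin{equation}\label{eq:greedy}
\bigl(Y-k(s+2)D\bigr)^s.
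\end{equation}

\section{Proof of Theorem~\ref{thm:local}}\label{sec:local}

We give each vertex a long list of possible values. We then shorten the lists repeatedly until only constraints on pairs remain, and finally choose one value from each list.

\begin{definition}\label{def:system}
An \emph{$m$-system} on a set $V$ of vertices with weights $\omega_v$ consists of disjoint \emph{lists} $X_v$ of $m$ \emph{candidates}, and of \emph{conflicts} of two kinds. Every conflict has two \emph{ends}, which are candidates of different vertices.
\begin{itemize}
\item A \emph{hard} conflict has one \emph{bad tuple}, namely the pair of its ends.
\item A \emph{soft} conflict $f$ has $k-2$ further vertices, its \emph{sides}. It has a nonempty set of bad tuples, each consisting of the two ends and one candidate of every side. If there are $\beta_fm^{k-2}$ of them, then $\beta_f$ is the \emph{density} of $f$.
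\end{itemize}
The vertices of a conflict are its sides and the vertices owning its ends. The \emph{incidence graph} $\Gamma$ joins each vertex to its candidates, and each conflict to its ends and sides. We require that two conflicts share at most one vertex, and that
\begin{equation}\label{eq:girth}
\text{no cycle of $\Gamma$ of length at most $m^2$ contains a member of $V$.}
\end{equation}
A \emph{solution} is a choice of one candidate from each list that contains no bad tuple.
\end{definition}

Short cycles made of conflicts and their ends are allowed, and cannot be avoided in general. A candidate $q$ inherits the weight $\omega(q)$ of its vertex. Put
\[
d(q)=\frac1m\sum_{\{q,q'\}\text{ hard}}\omega(q'),\qquad \bar d(v)=\frac1m\sum_{q\in X_v}d(q).
\]
The \emph{load} of a family of soft conflicts is the largest number of their bad tuples through one candidate, divided by $m^{k-1}$. Restricting all lists to $n$-element subsets gives an $n$-system. A conflict \emph{survives} in it if one of its bad tuples does.

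\begin{lemma}\label{lem:sample}
In the setting of Theorem~\ref{thm:local}, let $1/\Delta\ll1/m\ll\gamma\ll1/R,\eps,1/K,1/k$. There are a partition $W_1,\dots,W_R$ of $V(L)$ and an $m$-system on $V(L)$, with the candidates of each $v$ labeled by values of $x_v$, such that
\begin{enumerate}[label={\rm({\bfseries B\arabic*})}]
\item the labels of any solution avoid all the events $B_e$;
\item $d(q)\le3kK^2$ and $\bar d(v)\le(1-\eps)\omega_v+2\gamma$ for all $q$ and $v$;
\item the soft conflicts have densities at most $1-\eps/2$ and load at most $2K$;
\item the soft conflicts with two vertices in a common part $W_j$ have load at most $k^2K/R$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:shrink}
Let $1/m\ll1/n\ll\gamma,\eps,1/K,1/k$. Consider an $m$-system with weights in $[1,K]$, all $d(q)\le K$ and all densities at most $1-\eps$. Let its soft conflicts be split into families $\mathcal E,\mathcal A_1,\mathcal A_2$ of load at most $K$. Suppose that either
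\begin{enumerate}[label={\rm(\alph*)}]
\item some set $W\subseteq V$ contains exactly one vertex, and no side, of each member of $\mathcal E$; or
\item the load of $\mathcal E$ is at most $n^{-10k}$.
\end{enumerate}
Then there is a restriction to an $n$-system in which no member of $\mathcal E$ survives, and in which all $d(q)$, $\bar d(v)$, $\beta_f$ and the loads of $\mathcal A_1,\mathcal A_2$ have increased by at most $2\gamma$.
\end{lemma}

\begin{lemma}\label{lem:hard}
Let $1/m\ll\eps,1/K$. An $m$-system with weights in $[1,K]$ and no soft conflicts has a solution if $d(q)\le K$ and $\bar d(v)\le(1-\eps)\omega_v$ for all $q$ and $v$. This remains true without condition~\eqref{eq:girth}.
\end{lemma}

We first derive the theorem from these three lemmas.

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Choose
\[
1/\Delta\ll1/m_0\ll1/m_1\ll\dots\ll1/m_R\ll\gamma\ll1/R\ll1/n\ll\eps,1/K,1/k,
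\]
and take the $m_0$-system given by Lemma~\ref{lem:sample}. Call a soft conflict \emph{crossing} if its vertices lie in distinct parts. For $j=1,\dots,R$, pass to an $m_j$-system by Lemma~\ref{lem:shrink}(a), with $W=W_j$ and with $4kK^2,\eps/4$ in place of $K,\eps$. Here $\mathcal E$ consists of the crossing conflicts with an end at a vertex of $W_j$, the family $\mathcal A_1$ of the other crossing conflicts, and $\mathcal A_2$ of the remaining soft conflicts.

After these steps no crossing conflict survives. So the soft conflicts have load at most $k^2K/R+2R\gamma\le n^{-10k}$. Lemma~\ref{lem:shrink}(b), with $\eps/8$ in place of $\gamma$, now gives an $n$-system with no soft conflicts and with $\bar d(v)\le(1-\eps/2)\omega_v$. It has a solution by Lemma~\ref{lem:hard}.
\end{proof}

\subsection{Choosing the lists}

\begin{proof}[Proof of Lemma~\ref{lem:sample}]
Apply Lemma~\ref{lem:quota} to a uniformly random partition, with one quota for each vertex and $b=1/\Delta$. We get a partition in which each vertex lies in at most $3k^2\Delta/(4R)$ edges that meet some part twice.

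Put $\theta=\Delta^{-1/(3k)}$. For $x\in B_e$ and $J\subseteq e$, let $\beta_J(x)$ be the probability of $B_e$ given that the coordinates in $J$ agree with $x$. Call $v\in e$ \emph{essential} for $x$ if $\beta_J(x)\le\theta$ for all $J\subseteq e\setminus\{v\}$.

\begin{claim}\label{cl:essential}
The set of $x\in B_e$ with fewer than two essential vertices has probability $O(\theta/\Delta)$.
\end{claim}

\begin{proof}
For $J\subseteq e\setminus\{v\}$, the $x\in B_e$ with $\beta_J>\theta$ and $\beta_{e\setminus\{v\}}<\theta^2$ have probability at most $\theta^2\PP(\beta_J>\theta)\le\theta\PP(B_e)$. So it suffices to fix $u\in e$ and bound the set of $x\in B_e$ with $\beta_{e\setminus\{v\}}(x)\ge\theta^2$ for all $v\ne u$.

From this set, repeatedly delete a nonempty fiber in a direction $v\ne u$ whose current measure is less than $\theta^3$. The deletions in direction $v$ remove probability at most $\theta^3\PP(\beta_{e\setminus\{v\}}\ge\theta^2)\le\theta\PP(B_e)$. If anything remained, then induction on the number of directions would give a value of $x_u$ with $\PP(B_e\mid x_u)\ge\theta^{3(k-1)}>K/\Delta$, contrary to~\ref{A1}.
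\end{proof}

Label the $m$ candidates of each $v$ by independent copies of $x_v$, and regard each list as one random variable. A tuple of candidates on an edge $e$ is \emph{bad} if its labels lie in $B_e$, and $e$ is \emph{active} if it has a bad tuple. On each active edge choose, by a fixed rule, a \emph{leading} bad tuple and two of its candidates as ends. We take the ends at essential vertices when possible. If the ends lie at $u,v$ and $\beta_{\{u,v\}}>1-\eps$, then $e$ gives a hard conflict. Otherwise it gives a soft conflict with all the bad tuples on $e$.

For a candidate $q$ of $v$, let $d^*(q)$ be the sum over $u$ of $\omega_u$ times the probability of the event defining $h_{uv}$, given that $x_v$ is the label of $q$. Then $d^*(q)\le2kK^2$ by~\ref{A1}, and $\EE d^*(q)\le(1-\eps)\omega_v$ by~\ref{A2}. A \emph{loose cycle} is a cyclic sequence of at least three edges in which consecutive edges meet, at distinct vertices called \emph{junctions}, and other pairs of edges are disjoint. We forbid the following events.
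\begin{enumerate}[label=(\arabic*)]
\item The average of $d^*$ over a list exceeds its expectation by more than $\gamma$.
\item A bad tuple has fewer than two essential vertices, or two bad tuples on one edge use different candidates at a vertex essential for one of them.
\item Two candidates at $u,v\in e$ with $\beta_{\{u,v\}}\le1-\eps$ lie in more than $(1-\eps/2)m^{k-2}$ bad tuples.
\item At most $m^2$ active edges form a loose cycle, and at some junction the two edges do not have a common end.
\end{enumerate}
We bound the total probability of the events involving a given list. For (1) it is $O(1/(\gamma^2m))$. For (2) it is $O_m(\theta)$, by Claim~\ref{cl:essential} and the definition of an essential vertex.

For (3), count sequences of $s=\lfloor\sqrt m\rfloor$ disjoint ways to extend the two candidates to a bad tuple. By~\eqref{eq:greedy} and Markov's inequality, the conditional probability of (3) is at most $(\beta_{\{u,v\}}/(1-3\eps/4))^s\le\beta_{\{u,v\}}e^{-\Omega(\sqrt m)}$. Since $\EE\beta_{\{u,v\}}\le K/\Delta$, the total is $O(m^2)e^{-\Omega(\sqrt m)}$.

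For (4), linearity shows that a vertex lies in $O_m(\Delta^{\ell-1})$ loose cycles with $\ell$ edges. Fix one, and fix the positions of its leading tuples in the lists. If two consecutive tuples use different candidates at their junction, then the tuples can be ordered so that each shares at most one candidate with the earlier ones. They are then all bad with probability at most $(K/\Delta)^\ell$. Otherwise, unless (2) occurs, some tuple has an essential vertex that is not one of its two junctions $y,z$. Then $\beta_{\{y,z\}}\le\theta$, and exposing this tuple last gives the bound $(K/\Delta)^{\ell-1}\theta$. We need only forbid (4) when (2) fails on all edges of the cycle, so the total is $O_m(\theta)$.

We use three quotas for each candidate $q$, with one term for each edge through its vertex. The first is $d(q)$, whose conditional mean is at most $d^*(q)$. In the second, the term of $e$ is $m^{1-k}$ times the number of bad tuples on $e$ containing $q$, truncated at $1/m$. Its conditional mean is at most $K$. The third is the same sum over the edges that meet some part twice, with conditional mean at most $3k^2K/(4R)$.

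Take an outcome given by Lemma~\ref{lem:quota}, with $\zeta_u=\zeta$ for all lists and $1/m\ll\zeta\ll\gamma$. As (2) fails, all bad tuples on an edge contain its ends. So the conflicts are well defined and the truncation has no effect. Properties (B1)--(B4) follow.

Finally, suppose that a cycle of $\Gamma$ of length at most $m^2$ passes through $z\in V$. Then there is a sequence of at most $m^2$ active edges, consecutive ones meeting outside $z$, whose first and last members contain $z$ but have no common end at $z$, and whose other members avoid $z$. By linearity a shortest such sequence is a loose cycle, which is excluded by (4). So~\eqref{eq:girth} holds.
\end{proof}

\subsection{Removing soft conflicts}
The vertices outside $W$ will choose sublists uniformly. The vertices in $W$ then avoid $\mathcal E$, using weights that keep every candidate about equally likely. These weights average to $1$ over the choices of the sides alone, and sides lie on no short cycles. This is why short cycles through ends create no correlations. A small fraction of the vertices will behave atypically. In the spirit of Beck~\cite{Beck}, we arrange that they form small components, which we repair directly.

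\begin{proof}[Proof of Lemma~\ref{lem:shrink}]
In case (b) put $W=\emptyset$. We shall \emph{select} $n+3$ candidates from each list and later discard three.

\smallskip\noindent\emph{Step 1: the random selection.}
The vertices outside $W$ select uniformly and independently. In case (a), for $f\in\mathcal E$ let $M_f$ be the event that no bad tuple of $f$ has all of its side candidates selected. Clearly $1-\PP(M_f)\le(n+3)^{k-2}\beta_f$. If the sides sampled with replacement, then Jensen's inequality, applied once for each side, would give $\PP(M_f)\ge\eps^{(n+3)^{k-2}}$. As $m$ is large, at least half of this bound holds without replacement.

Let $\xi_f=\one_{M_f}/\PP(M_f)$ if the end of $f$ outside $W$ is selected, and $\xi_f=1$ otherwise. For a candidate $q$ of $v\in W$, let $w(q)$ be the product of $\xi_f$ over the $f\in\mathcal E$ with end $q$. Conflicts at $v$ share no other vertex, so all these factors are independent. Hence $\EE w(q)=1$ and
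\[
\EE w(q)^2=\prod_f\bigl(1+O_n(\beta_f/m)\bigr)=O_n(1),
\]
because $\sum_f\beta_f\le Km$. Let $w'(q)=w(q)$ if $w(q)\le m^{1/4}$, and $w'(q)=0$ otherwise. Call $v$ \emph{deficient} if $\sum_{q\in X_v}w'(q)<(1-1/n)m$. By Hoeffding's inequality this has probability at most $\exp(-m^{1/3})$.

A deficient vertex selects nothing. Any other $v\in W$ draws $n+3$ distinct candidates one at a time, with probabilities proportional to $w'$, using its own source of randomness. In case (a), no bad tuple of $\mathcal E$ is selected. Put $\theta=(n+6)/m$.

\begin{claim}\label{cl:spread}
Let $H$ be a connected subgraph of $\Gamma$ of diameter at most $5m$, which in case (a) contains no member of $\mathcal E$. Then any set $Q$ of candidates in $H$ is selected with probability at most $\theta^{|Q|}$.
\end{claim}

\begin{proof}
This is clear in case (b). In case (a), let $Q_W$ be the part of $Q$ at vertices of $W$. Each draw gives $q$ with probability at most $w(q)/((1-2/n)m)$. So, given the choices outside $W$, the set $Q_W$ is selected with probability at most $\prod_{q\in Q_W}\theta w(q)$. Consider the conflicts $f$ whose factors $\xi_f$ occur in this product. A side $z$ of such an $f$ is not a vertex of another one, and has no candidate in $Q$. Otherwise the edge $zf$ would lie on a cycle contradicting~\eqref{eq:girth}. We may therefore average over the selections of these sides first. This replaces every $\xi_f$ by $1$ and does not affect the selection of $Q\setminus Q_W$.
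\end{proof}

\noindent\emph{Step 2: tests.}
The following weighted families of sets of candidates are called \emph{tests}. Weights are $1$ unless specified.
\begin{enumerate}[label=(T\arabic*)]
\item For each $q$ and $i\in\{1,2\}$: the sets $\tau\setminus\{q\}$, where $\tau$ is a bad tuple of $\mathcal A_i$ with end $q$.
\item For each $q$: the singletons $\{q'\}$ with $\{q,q'\}$ hard, with weights $\omega(q')$.
\item For each $f\in\mathcal A_1\cup\mathcal A_2$: the bad tuples of $f$ with their ends removed.
\item For each $q$ and $i$: the sets $\tau\setminus\{q\}$, where $\tau\ni q$ is a bad tuple of $\mathcal A_i$ and $q$ is not an end.
\item For each $v$: the singletons $\{q\}\subseteq X_v$, with weights $d(q)$.
\end{enumerate}
A test consisting of $j$-sets has total weight $ym^j$ for some $y\le K$. It \emph{overflows} if its selected members have weight more than $(y+\gamma)n^j$.

A \emph{certificate} for an event is a sum $\sum_Qc_Q\one_{Q\text{ selected}}$, with $c_Q\ge0$, that is at least $1$ on the event. Its \emph{cost} is $\sum_Qc_Q\theta^{|Q|}$. In any test, the selected members through one candidate have weight at most $K(n+3)^{j-1}$. Apply~\eqref{eq:greedy} with $s=\lfloor\sqrt n\rfloor$. It shows that an overflow has a certificate, made of members of the test that avoid any $2k$ prescribed candidates, of cost at most
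\[
\left(\frac{y(n+6)^j}{(y+\gamma/2)n^j}\right)^s\le y\,n^{-10k}.
\]

Call a selected candidate $q$ \emph{spoiled} if one of the following holds: one of its tests (T1), (T2) overflows; $q$ is an end of a conflict whose other end is selected and whose test (T3) overflows; or $q$ is an end of a selected bad tuple of $\mathcal E$. The last happens only in case (b), where the sum over these tuples is a certificate of cost at most $(n+6)^{k-1}n^{-10k}$. So, given that $q$ is selected, being spoiled has a certificate of cost at most $n^{-5k}$ that uses only conflicts with end $q$.

A vertex \emph{fails} if it has three spoiled candidates, or a test (T4) of one of its selected candidates overflows, or its test (T5) overflows.

\smallskip\noindent\emph{Step 3: excluding long chains of failures.}
A \emph{chain} is a path in $\Gamma$ containing exactly $m$ conflicts $f_1,\dots,f_m$, which enters and leaves each of them through its ends, and starts and finishes at ends of $f_1$ and $f_m$. It is \emph{bad} if each $f_a$ has a selected bad tuple $\tau_a$ and a failing vertex. In case (a), a bad chain contains no member of $\mathcal E$. By~\eqref{eq:girth}, only consecutive conflicts of a chain share a vertex, and this vertex owns an end of both.

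Fix a chain and the tuples $\tau_a$. Let $H_0\subseteq\Gamma$ consist of the chain together with the vertices and candidates of these tuples. For each odd $a$ choose a vertex $v_a$ of $f_a$; these vertices are distinct. We certify the failure of $v_a$ without reusing the edges of $H_0$, as follows.
\begin{itemize}
\item Among three spoiled candidates, one lies outside $H_0$. Summing over it gives cost at most $(n+6)n^{-5k}$.
\item For (T4), sum over the candidate and use members avoiding the ends of $f_a$. At most two candidates of $v_a$ lie in $H_0$, so the cost is at most $2K(n+8)n^{-10k}$.
\item For (T5), avoid the candidates in $H_0$. The cost is at most $Kn^{-10k}$.
\end{itemize}
Each set in these certificates lies in branches of bounded depth attached to $v_a$ by edges outside $H_0$. By~\eqref{eq:girth}, such a branch meets $H_0$ only in $v_a$, and branches at different $v_a$ are disjoint. So we may multiply the certificates and apply Claim~\ref{cl:spread}. After summing over the $k$ choices of each $v_a$,
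\[
\PP(\text{the chain is bad})\le(n^{-4k})^{m/2}\sum_{\tau_1,\dots,\tau_m}\theta^{|\tau_1\cup\dots\cup\tau_m|}.
\]
Now sum over the chains through a given candidate by growing them from it. In each step we may switch to another candidate of the same list, and then add a bad tuple. This contributes a factor at most $(n+7)\cdot4K(n+6)^{k-1}\le n^{k+1}$. The candidate has at most $2m$ possible places on the chain, so the total is at most $2m\cdot4^{-m}$.

The degrees in $\Gamma$ are at most $m^{k+1}$. The event that a chain is bad depends only on the randomness of vertices within distance $15$ of its candidates, and deficiency is local in the same sense. Apply Lemma~\ref{lem:LLL} with $\zeta_u=1/(10D)$, where $D=m^{20(k+1)}$. Since
\[
D\bigl(2m\cdot4^{-m}e^{m/5}+2\exp(-m^{1/3})\bigr)\le1/(20D),
\]
there is a selection with no deficient vertex and no bad chain. Fix it.

\smallskip\noindent\emph{Step 4: the repair.}
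Join two candidates if they are the ends of a conflict that has a selected bad tuple and a failing vertex. Call the nontrivial components of this graph \emph{clusters}. These conflicts, their ends and the vertices owning these ends span a subgraph of $\Gamma$, from which we omit the edges to sides. It has no cycle through $V$, since such a cycle would be longer than $m^2$ and would contain a bad chain. Thus each cluster has at most one candidate in each list, and the incidence graph of clusters and vertices is a forest.

Root each tree at a vertex. In each cluster, discard all candidates except the one at its parent. Every vertex loses at most one candidate, and no conflict with a failing vertex survives. At each vertex that does not fail, also discard the at most two spoiled candidates. Finally trim all lists to size $n$. A surviving conflict has no failing vertex and no spoiled end, so (T1)--(T5) give the required bounds.
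\end{proof}

\subsection{Hard conflicts}
Lemma~\ref{lem:hard} is a weighted variant of the results in~\cite{GS,KK}.

\begin{proof}[Proof of Lemma~\ref{lem:hard}]
Let $1/m\ll\theta\ll\zeta\ll\gamma\ll1/T\ll\eps,1/K$, and put
\[
r(q)=1-\theta\bigl(d(q)+\eps/2\bigr),\qquad r_v=1-\theta(1-\eps/2)\omega_v .
\]
The average of $r(q)$ over $X_v$ is at least $r_v$. The numbers $\theta\omega_v(1-\eps/4)r_v^j$ for $0\le j\le T/\theta$ have sum at least $1$. So we can give each $v$ an independent random \emph{round} $j(v)$ whose probabilities are bounded by these numbers. Put $n_v=(1-\eps/4)r_v^{j(v)}m$, and note that $r_v^{j(v)}\ge e^{-2KT}$. For each $q$ and $j$, the sum in
\begin{equation}\label{eq:rounds}
\sum\bigl\{1/n_u: j(u)=j,\ q\text{ conflicts with a candidate of }u\bigr\}\le1-r(q)
\end{equation}
has mean at most $\theta d(q)$. By Lemma~\ref{lem:quota}, with tolerance $\theta\eps/2$, we can fix rounds for which~\eqref{eq:rounds} always holds.

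In round $j$ we choose the candidates of the vertices with $j(v)=j$. A candidate is \emph{free} if it conflicts with no candidate chosen so far. We maintain that before round $j$, each $v$ with $j(v)\ge j$ satisfies
\begin{equation}\label{eq:free}
\frac1m\sum_{q\in X_v\text{ free}}r(q)^{j(v)-j}\ge r_v^{j(v)}-j\theta\gamma .
\end{equation}
For $j=0$ this follows from convexity. In round $j$, each $u$ with $j(u)=j$ has at least $n_u$ free candidates by~\eqref{eq:free}, and picks one uniformly. Forbid conflicting picks. By~\eqref{eq:rounds}, they have total probability at most $2K\theta$ at each vertex.

For $j(v)>j$, let $Y_v$ be the sum of $r(q)^{j(v)-j-1}/m$ over all conflicts between a free $q\in X_v$ and a picked candidate. By~\eqref{eq:rounds},
\[
\EE Y_v\le\frac1m\sum_{q\in X_v\text{ free}}\bigl(r(q)^{j(v)-j-1}-r(q)^{j(v)-j}\bigr).
\]
So $Y_v/\theta$ is a quota with mean at most $2K$ and terms at most $1/(\theta m)$. Lemma~\ref{lem:quota} gives non-conflicting picks with $Y_v\le\EE Y_v+\theta\gamma$ for all $v$. This yields~\eqref{eq:free} for $j+1$.
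\end{proof}

\section{Embedding lemma for the extremal case}\label{sec:extremal}

In this section we prove Lemma~\ref{lem:extremal}. Choose
\[
1/\Delta\ll\delta\ll1/m\ll\zeta\ll\eta\ll\rho\ll1/K,1/R,\alpha\ll1/k,
\]
and put $\xi=\delta^{1/10}$. Recall that $\PP(B\mid c_j)\le k/\Delta$ for all $j$.

The \emph{main pair} of a tuple is $(c_{i+1},c_i)$. An ordered pair of colors is \emph{tight} if the probability of $B$ given this main pair exceeds $1-\alpha$. Two colors \emph{clash} if they form a tight pair in some order. Each color clashes with a set of measure at most $4k/\Delta$.

Let $B'$ be the set of tuples in $B$ whose main pair is not tight, and let $G$ be the set of tuples outside $B$ whose main pair is tight. Put $\sigma=\mu^k(B')$ and $\lambda=\mu^k(G)$, and let $h$ be the measure of the tight pairs. The pairs counted by $h_{i,i+1}$ are tight, have measure at most $2/\Delta$, and account for all of $B$ except a set of measure at most $2\delta/\Delta$. Hence
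\begin{equation}\label{eq:masses}
h=p+\lambda-\sigma,\qquad\sigma,\lambda\le4\delta/\Delta .
\end{equation}

As in R\"odl's construction, the main task is to find $\Delta+1$ mutually compatible colors. Since $1/\Delta-p$ may be arbitrarily small, we can afford no error term. Every loss will be charged to a gain of the same order.

\subsection{Finding $\Delta+1$ compatible colors}

\begin{definition}
A \emph{kit} is a finite set $\Omega$ of \emph{tokens}, each having a color in $C$, partitioned into \emph{items}. An item is a single token or a \emph{gadget}, which is a $k$-tuple of tokens whose colors form a member of $G$. The single tokens and the main pairs of the gadgets are the \emph{points} of the kit. The other tokens are \emph{completions}.

Let $\nu$ be the measure on $C\sqcup\Omega$ that equals $\mu$ on $C$ and gives each token mass $1/\Delta$. A $k$-tuple over $C\sqcup\Omega$ is \emph{dangerous} if its colors form a member of $B'$ and its tokens belong to distinct items. For $x\in C\sqcup\Omega$, let
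\[
\deg(x)=\Delta\sum_{j=1}^k\nu^{k-1}\bigl(\text{ways to extend $x$, in position $j$, to a dangerous tuple}\bigr).
\]
\end{definition}

\begin{lemma}\label{lem:kit}
There are a kit, a partition $I_0,I_1,\dots,I_r$ of its points, and a set $C_0\subseteq C$ with $\mu(C_0)\ge1-\xi$ such that the following hold.
\begin{enumerate}[label={\rm({\bfseries C\arabic*})}]
\item\label{C1} There are between $\Delta+1$ and $3\Delta$ points, and $|I_a|\ge\rho\Delta$ for all $a$.
\item\label{C2} The main pairs of gadgets lie in $I_1\times I_2$. Every other tight pair $(x,y)\in I_a\times I_b$ of distinct points has $a>b\ge1$.
\item\label{C3} Every token has degree at most $K$ and clashes with at most $K$ tokens of other items.
\item\label{C4} Every color in $C_0$ has degree at most $\xi$ and clashes with no completion.
\item\label{C5} Each $x\in I_0$ has a probability measure $\nu_x$ on the colors in $C_0$ that clash with no point other than $x$, and $\sum_{x\in I_0}\nu_x\le\Delta\mu/\rho$.
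\end{enumerate}
\end{lemma}

\begin{proof}
In this proof, implicit constants and the small constants $\kappa_0,\dots,\kappa_3>0$ depend only on $k$.

\smallskip\noindent\emph{Step 1: a random sequence.}
We use a two-sided version of the Caro--Wei proof of Tur\'an's theorem (see~\cite{AS}). Take a Poisson process on $C\times[0,\infty)$ with intensity $\Delta\mu\times d\tau$, so that each point has a color and a time $\tau$. Independently, give each unordered pair of points at most one \emph{label}. A label consists of an ordering of the pair and colors $z\in C^{k-2}$ that extend it, as the main pair, to a member of $G$. Each such label has probability $2\mu^{k-2}(z)$, so a pair is labeled with probability at most $4\alpha$. Draw an arc $x\to y$ if $(x,y)$ is tight and $\{x,y\}$ has no label.

For a point of color $c$, let $d^+(c)$, $d^-(c)$ and $d^*(c)$ be the rates per unit time of its out-neighbors, its in-neighbors and all its neighbors. They are at most $4k$. Put $d=(d^++d^-)/2$ and $a=d^*-d$. Then $2a$ is the rate of points joined to it by exactly one arc. By~\eqref{eq:masses},
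\begin{equation}\label{eq:meand}
\EE_\mu d\le\Delta(h-2\lambda)<1-\Delta(\lambda+\sigma).
\end{equation}
Call $c$ \emph{high} if $d^*(c)>3/2$, and put
\[
\Theta=\Delta^2(\lambda+\sigma)+\Delta\,\EE_\mu a+\Delta\,\mu(\text{high colors}).
\]

Go through the points in order of time and build a sequence. If a point has no earlier in-neighbor in the process, add it at the back. Otherwise, if it has no earlier out-neighbor, add it at the front. As an exception, a point with $\min(d^+,d^-)<1/10$ and $\tau>10$ is never added. We call the added points \emph{kept}. Every arc between kept points goes backwards in the sequence.

The expected number of kept points of color $c$ is $\Delta\mu(c)f(c)$, where $f\ge\int_0^{10}e^{-\tau/10}\,d\tau>6$ if $\min(d^+,d^-)<1/10$, and otherwise
\[
f=\frac1{d^+}+\frac1{d^-}-\frac1{d^*}\ge\frac2d-\frac1{d+a}=2-d+\frac{(d-1)^2}{d}+\frac{a}{dd^*}.
\]
A high color has $d>5/4$ or $a>1/4$. So in both cases $f\ge2-d+\kappa_0(a+\one_{\text{high}})$. By~\eqref{eq:meand}, the expected number of kept points is \emph{strictly} greater than $\Delta+\kappa_0\Theta$.

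\smallskip\noindent\emph{Step 2: cleaning.}
Suppose that the process contains $j$ prescribed points, with times $\tau_1,\dots,\tau_j$ and prescribed labels between them. By considering the latest one, they are all kept with probability $O(e^{-(\tau_1+\dots+\tau_j)/(10j)})$. Apply the Mecke formula, which computes expected sums over $j$-tuples of a Poisson process by integrating over $j$ added points (see~\cite{LP}). It shows that, for upper bounds on expected counts of bounded configurations, kept points may be treated as independent with intensity $O(\Delta)\mu$. A labeled pair with tuple $g\in G$ then has intensity $O(\Delta^2)\mu^k(g)$. So each of its $k$ coordinates again has intensity $O(\Delta)\mu$.

Two kept points that clash are labeled or joined by exactly one arc. Hence the expected number of such pairs is $O(\Theta)$. We make three deletions.

First, delete every kept point that lies in a labeled pair of kept points and clashes with a third kept point. Labeled partners of a point have rate $O(\alpha)$, so the expected loss is $O(\alpha\Theta)$. The remaining labeled pairs are disjoint and clash with no other point. Turn them into gadgets, with completions given by their labels. This defines a kit.

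Second, divide time into $R^2$ intervals of length $1/R$ and the interval $[R,\infty)$. Distinguishing front from back, this cuts the sequence into $2R^2+2$ consecutive \emph{classes}. Delete all points joined by an arc to a point of their own class. The expected loss is $O(\Theta/R)$.

Third, delete every item containing a token that violates~\ref{C3}. The expected sum of the degrees of all tokens is $O(\Delta^2\sigma)$, and the expected number of clashing pairs of tokens from different items is $O(\Theta)$. So the expected loss is $O(\Theta/K)$.

Let $N$ be the number of remaining points. Let $Y$ count those that are high or clash with another point, so $\EE Y=O(\Theta)$. Let $\Sigma$ be the number of gadgets plus the sum of the degrees of all tokens. We claim that
\[
\EE\Sigma^2=O\bigl(\Delta^2(\lambda+\sigma)\bigr)\cdot O\bigl(\Delta^2(\lambda+\sigma)+1\bigr)=O(\delta\Delta\Theta).
\]
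To see this, expand $\Sigma$ as a weighted count of gadgets and dangerous tuples, and fix the items in the first factor of $\Sigma^2$. In the second factor, terms using only new items contribute $O(\Delta^2(\lambda+\sigma))$, and old gadgets contribute $O(1)$. Tuples with exactly one old token contribute $O(1)$, since $\PP(B\mid c_j)\le k/\Delta$. Tuples with two or more old tokens contribute $O(1)$, since each token has mass $1/\Delta$. This proves the claim. Therefore
\[
\EE\bigl(N-\kappa_1Y-\Sigma^2/(\sqrt\delta\Delta)\bigr)>\Delta .
\]
Fix an outcome in which this quantity exceeds $\Delta$. Then $N\ge\Delta+1$, $Y\le(N-\Delta)/\kappa_1$ and $\Sigma\le\delta^{1/4}N$. If $N>3\Delta$, retain between $2\Delta$ and $3\Delta$ points, choosing the items with the smallest contribution to $\Sigma$ per point. In either case we now have $\Sigma\le3\delta^{1/4}\Delta$.

The dangerous tuples have measure at most $\sigma+\Sigma/\Delta^2$, so $\EE_\mu\deg=O(\delta^{1/4})$. The colors that clash with a completion have measure $O(\Sigma/\Delta)$. Hence the set $C_0$ of colors satisfying~\ref{C4} has measure at least $1-\xi$. Further deletions preserve~\ref{C3} and~\ref{C4}.

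\smallskip\noindent\emph{Step 3: the partition.}
Put $\kappa_2=\kappa_1/(200k)$. Suppose first that $N\le(1+\kappa_2)\Delta$, so $Y\le\Delta/(200k)$. Call the points not counted by $Y$ \emph{plain}. A plain point clashes with a set of measure at most $3/(2(1-4\alpha)\Delta)$. Thus a random color clashes on average with at most $1.6$ plain points and at most $0.02$ other points. So the colors in $C_0$ that clash with at most one plain point, and with no other point, have measure at least $0.1$.

If those that clash with no point have measure at least $0.05$, let every $\nu_x$ be $\mu$ conditioned on them. Otherwise, for a plain point $x$, let $C_x$ be the set of colors in $C_0$ that clash with $x$ and no other point. These sets are disjoint, each has measure at most $2/\Delta$, and their total measure is at least $0.05$. So at least $\Delta/100$ of them have measure at least $1/(100\Delta)$, and for these we put $\nu_x=\mu(\cdot\mid C_x)$. In both cases we can choose a set $I_0$ of $\lceil\rho\Delta\rceil$ plain points satisfying~\ref{C5}.

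Let $I_1,\dots,I_r$ be the classes in order, with $I_0$ removed. Move the main pair of every gadget into $I_1\times I_2$. Then redistribute plain points so that every part has size at least $\rho\Delta$. The moved points clash with no point outside their own item, so~\ref{C2} holds.

Suppose now that $N>(1+\kappa_2)\Delta$. Delete all gadgets, and then delete each point independently with probability $\kappa_2/4$. A random color clashes on average with at most $12k$ points. By Jensen's inequality, the colors that clash with no remaining point have expected measure at least $(\kappa_2/4)^{12k}$. With probability $1-o(1)$, at least $(1+\kappa_2/2)\Delta$ points remain. Fix such an outcome in which the colors in $C_0$ that clash with no point have measure at least $\kappa_3$, and let every $\nu_x$ be $\mu$ conditioned on them.

Greedily choose a set $I_0$ of $\lceil\rho\Delta\rceil$ pairwise non-clashing points, and delete the at most $K|I_0|$ points clashing with them. Remove $I_0$ from the classes, and delete the classes left with fewer than $\rho\Delta$ points. More than $\Delta$ points remain, and we let $I_1,\dots,I_r$ be the remaining classes.
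\end{proof}

\subsection{Coloring the faces}

For a $(k-2)$-set $T\subseteq[t]$, the \emph{line} of $T$ consists of the faces $T\cup\{a\}$ whose $i$th smallest element is $a$. We call $a$ the \emph{position} of the face. The lines partition the faces, and the positions on a line form an interval of size at most $\Delta+1$. Exactly two faces of an edge lie on a common line. They are its \emph{main faces}, and in order of position they carry its main pair.

A line is \emph{long} if it has more than $(1-\eta)\Delta$ faces, and \emph{short} otherwise. Let $Z$ consist of the first and the last $\lceil\eta\Delta\rceil+k$ elements of $[t]$. For a long line, $T\subseteq Z$ and every element outside $Z$ is a position. We color the long lines from the kit, and use the freedom on the short lines to repair the damage.

\begin{proof}[Proof of Lemma~\ref{lem:extremal}]
Take the kit from Lemma~\ref{lem:kit}. Split the positions of each long line into sets $P_0,\dots,P_r$ with $|P_a|\le|I_a|$, such that $P_0$ contains the positions in $Z$ and $P_1<\dots<P_r$. Choose independently
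\begin{itemize}
\item for each long line and each $a$, a uniform injection $P_a\to I_a$, which \emph{places} points at positions;
\item for each long line and each $x\in I_0$, a color of law $\nu_x$, the \emph{twin} of $x$;
\item for each face on a short line, a list of $m$ independent colors of law $\mu(\cdot\mid C_0)$.
\end{itemize}
These choices give the faces \emph{options}. A face on a long line has one option: the point placed there if its position is outside $Z$, and the twin of that point otherwise. A face on a short line has its list entries as options. Finally, if the main pair of a gadget is placed at positions $a<b$ on the line of $T$, we call $T\cup\{a,b\}$ a \emph{gadget edge}. Each of its other faces gets the corresponding completion as an option. These faces have two elements outside $Z$, so they lie on short lines. By counting elements outside $Z$ we also see that
\begin{equation}\label{eq:geometry}
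\begin{gathered}
\text{if a face $S$ has a token as an option and $w\notin Z\cup S$, then}\\
\text{no face of $S\cup\{w\}$ lies on a long line other than the line of $S$.}
\end{gathered}
\end{equation}

\smallskip\noindent\emph{Step 1: forbidden configurations.}
Call list entries and twins \emph{ordinary}. The \emph{codegree} of two options on two faces of an edge is the $\nu^{k-2}$-measure of the ways to extend them to a dangerous tuple. An ordinary option and a token have codegree at most $\xi$, by~\ref{C4} and because the token has mass $1/\Delta$. Two faces on a short line are \emph{linked} if their lists contain a clashing pair. We forbid the following configurations.
\begin{enumerate}[label=(F\arabic*)]
\item Two tokens of one item, coming from different long lines, on two faces of an edge; or two completions on one face.
\item Two clashing twins, or two clashing completions, on two faces of a line.
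\item Two ordinary options with codegree greater than $\sqrt\xi$.
\item An edge with a token or twin specified on some of its faces, including all faces on long lines, such that for every $j\in[m]$ the $j$th list entries on the other faces complete them to a tuple in $B$. Here the tokens belong to distinct items, and the specified options do not include a tight main pair.
\item Dangerous tuples of options on two different edges $e,e'$, using list entries at faces $S\subset e$ and $S'\subset e'$, together with a path of at most two links from $S$ to $S'$. We allow $S=S'$.
\end{enumerate}

We regard a configuration as the assignment of the placements, twins and entire lists that create its options. It mentions $O(k)$ sites. Its probability is at most its \emph{weight}, defined as the probability of its twins and lists multiplied by $2/(\rho\Delta)$ for each placement. From now on implicit constants depend on $k,K,\rho$, and on $m$ only where indicated.

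We estimate weights by adding one option at a time. An option is \emph{old} if the assignment made so far already creates it, and \emph{new} otherwise. There are $O(m)$ old options, on $O(1)$ faces. Summed over the ways in which it can arise, a new option on a given face contributes a factor
\begin{itemize}
\item $O(\mu(c))$ for a twin, or a list entry with a given index, of color $c$, by~\ref{C5};
\item $O(1/\Delta)$ for a given token;
\item $O(\eta/\Delta)$ for a given completion whose two placements are both new, because it can come from at most $|Z|$ lines.
\end{itemize}
The \emph{burden} of an option is the total weight of the forbidden configurations containing it, divided by its own weight.

\begin{claim}\label{cl:burden}
Tokens and twins have burden $O(\eta)$, and list entries have burden $O_m(\sqrt\xi)$.
\end{claim}

\begin{proof}
Types (F1) and (F2) involve no lists. In (F1), if the second token is a point, then~\eqref{eq:geometry} leaves $O(\eta\Delta)$ faces for it. If it is a completion, then there are $O(\Delta)$ choices of token and face, each contributing $O(\eta/\Delta)$. In (F2), a second twin has $O(\eta\Delta)$ possible faces, each contributing $O(1/\Delta)$. A second completion has $O(\Delta)$ possible faces and, by~\ref{C3}, $O(1)$ possible tokens. So both types contribute $O(\eta)$. Type (F3) contributes $O_m(\sqrt\xi)$ by~\ref{C4} and Markov's inequality.

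In (F4), either the tuple for $j=1$ or that for $j=2$ is dangerous, or both have tight main pairs. By~\ref{C4}, the latter requires lists on both main faces, and contributes $O(\Delta^{-2})$ per edge. So (F4) contributes $O(\xi)$ to the burden of an ordinary option.

Now consider (F4) for a token on a face $S$. By~\ref{C3}, the same argument gives $O(\eta)$ for the edges $S\cup\{w\}$ with $w\in Z$, and $O(\eta)$ for the configurations that specify another completion. By~\eqref{eq:geometry}, two cases remain. If the token is the only specified option, then the $m$ tuples lie in $B$ independently, each with probability $O(1/\Delta)$. Otherwise the specified options are two points forming a main pair that is not tight. Then the first tuple is dangerous, and each further tuple lies in $B$ with probability at most $(1-\alpha)(1-\xi)^{-k}\le1-\alpha/2$. These two cases contribute $O(1/\Delta)+O((1-\alpha/2)^m)\le\eta$.

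In (F5) we may take the path as short as possible, so that the tuple on $e$ uses no list of the path except that of $S$, and similarly for $e'$. We may also omit configurations that contain one of type (F1) or (F3). By symmetry, we start from an option on $e$ or on the inner face of the path, and build the tuple on $e$, the path, and last the tuple on $e'$. The tuple on $e$ contributes $O_m(1)$. Each link contributes $O_m(1/\Delta)$ for each choice of the next face.

Consider the options in the tuple on $e'$ other than the one at $S'$. If all are new, this tuple contributes $O_m(\xi)$. If exactly one is old, it determines $e'$, and the codegree bounds give $O_m(\sqrt\xi)$. If two or more are old, the contribution is $O_m(1)$, and it remains to show that this case is negligible.

Suppose that $S'\ne S$, and let $b$ be the position of $S'$. For all but $O(1)$ values of $b$, no earlier face with an old option contains $b$. Then $e'\setminus\{b\}$ is the only other face of $e'$ that can have an old option. The exceptional values of $b$ contribute $O_m(1/\Delta)$.

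Suppose that $S'=S$, and write $e'=S\cup\{w\}$. An old option on another face of $e'$ belongs to a gadget edge that gives a completion to the tuple on $e$, say on the face $e\setminus\{y\}\ne S$. This gadget edge is $(e\setminus\{y\})\cup\{w\}$, and it has just one face in $e'$. Two such gadget edges would share a face. But different gadget edges cannot share a main face, and they share no other face by (F1). So this case does not occur.
\end{proof}

On each short line, say that two list entries \emph{conflict} if, in order of position, they form a tight pair. For an entry $q$, let $d(q)$ be $1/m$ times the number of entries conflicting with it. This is a quota. Its conditional mean $d^*(q)$ is at most $5k$, and by~\eqref{eq:masses},
\[
\EE d^*(q)\le(1-\eta)\Delta h/(1-\xi)^2\le1-0.9\eta .
\]
We also forbid
\begin{enumerate}[label=(F\arabic*),start=6]
\item a list on which $d^*$ has average greater than $1-0.8\eta$; or two lists on a line with more than one clashing pair.
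\end{enumerate}
These events have total probability $O(1/(\eta^2m))+O_m(1/\Delta)$ at each list.

The options involving a given site have total weight $m$ if the site is a list, and $O(1)$ otherwise. So by Claim~\ref{cl:burden}, Lemma~\ref{lem:quota} applies with $\gamma=\eta/10$, with $\zeta_u=\zeta$ for the lists, and with $\zeta_u=1$ for all other sites. Fix an outcome that avoids (F1)--(F6) and has $d(q)\le d^*(q)+\eta/10$ for all entries.

\smallskip\noindent\emph{Step 2: the coloring.}
Call a face \emph{free} if it lies on a short line and has no completion. Color every other face by its point, twin or completion, which is unique by (F1). Gadget edges then have tuples in $G$, and so outside $B$.

On any other edge, the tokens belong to distinct items by (F1). If such an edge has a main face that is not free, then its main pair will not be tight, whichever list entries we use. This follows from~\ref{C2} for two points, from~\ref{C5} for a point and a twin, from (F2) for two twins or two completions, and from~\ref{C4} for a completion and a list entry.

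Call an edge \emph{active} if some choice of list entries on its free faces gives it a tuple in $B'$. By (F4), each active edge has a choice of entries that gives a tuple outside $B$, and we color its free faces accordingly. By (F5), free faces of different active edges are distinct and not linked, and no face is linked to free faces of two active edges.

From the list of each uncolored face, remove the entries that conflict with an entry just used. An edge has at most two faces on a line, so by (F6) at most two entries are removed. Trim these lists to size $m-2$. With all weights equal to $1$, they satisfy $d(q)\le6k$ and $\bar d\le1-\eta/2$, and there is at most one conflict between any two of them. Lemma~\ref{lem:hard} colors the remaining faces without conflicts.

Gadget edges and active edges have tuples outside $B$. Every other edge has a tuple outside $B'$ whose main pair is not tight, and such a tuple is also outside $B$. Hence $K^{(k)}_t$ avoids $B$.
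\end{proof}

\section{Concluding Remarks}

The repeated use of Lemma~\ref{lem:shrink} makes our bound on $t_0$ enormous, and the method says nothing about small cliques. Some care is needed there. For example, $K^{(3)}_6$ has a second construction attaining~\eqref{eq:rodl}, given by the non-monochromatic triangles of a random $2$-coloring of pairs (see~\cite{Reiher}).

\begin{problem}
For each $k\ge3$, find the least $t_0$ for which Theorem~\ref{thm:main} holds. In particular, is $\pi_1(K^{(3)}_5)=2/3$?
\end{problem}

Theorem~\ref{thm:main} says that for cliques the error term in Theorem~\ref{thm:degree}(i) can be removed. Our proof of this uses the order structure of $K^{(k)}_t$, in that only a small proportion of the lines are long.

\begin{problem}
Let $k\ge3$ and let $\Delta$ be sufficiently large. Does every $k$-graph $F$ of maximum codegree $\Delta$ satisfy $\pi_{k-2}(F)\le1-1/\Delta$?
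\end{problem}

\begin{thebibliography}{99}

\bibitem{AKPSS} M. Ajtai, J. Koml\'os, J. Pintz, J. Spencer and E. Szemer\'edi. Extremal uncrowded hypergraphs. \emph{J. Combin. Theory Ser. A}, 32, 1982.

\bibitem{AS} N. Alon and J. H. Spencer. \emph{The Probabilistic Method}. Wiley, fourth edition, 2016.

\bibitem{Beck} J. Beck. An algorithmic approach to the Lov\'asz local lemma. I. \emph{Random Structures Algorithms}, 2, 1991.

\bibitem{Bucic} M. Buci\'c. The uniform Tur\'an density of the tetrahedron. arXiv:2609.11802.

\bibitem{DP} M. Delcourt and L. Postle. Finding an almost perfect matching in a hypergraph avoiding forbidden submatchings. arXiv:2204.08981.

\bibitem{ES} P. Erd\H os and V. T. S\'os. On Ramsey--Tur\'an type theorems for hypergraphs. \emph{Combinatorica}, 2, 1982.

\bibitem{ESp} P. Erd\H os and J. Spencer. Lopsided Lov\'asz local lemma and Latin transversals. \emph{Discrete Appl. Math.}, 30, 1991.

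\bibitem{GKL} F. Garbe, D. Kr\'al' and A. Lamaison. Hypergraphs with minimum positive uniform Tur\'an density. arXiv:2105.09883.

\bibitem{GKV} R. Glebov, D. Kr\'al' and J. Volec. A problem of Erd\H os and S\'os on 3-graphs. \emph{Israel J. Math.}, 211, 2016.

\bibitem{GJKKL} S. Glock, F. Joos, J. Kim, M. K\"uhn and L. Lichev. Conflict-free hypergraph matchings. \emph{J. London Math. Soc.}, 109, 2024.

\bibitem{GS} S. Glock and B. Sudakov. An average degree condition for independent transversals. \emph{J. Combin. Theory Ser. B}, 154, 2022.

\bibitem{KK} R. J. Kang and T. Kelly. Colorings, transversals, and local sparsity. \emph{Random Structures Algorithms}, 61, 2022.

\bibitem{Keevash-PG} P. Keevash. The Tur\'an problem for projective geometries. \emph{J. Combin. Theory Ser. A}, 111, 2005.

\bibitem{Keevash} P. Keevash. Hypergraph Tur\'an problems. In \emph{Surveys in Combinatorics 2011}. Cambridge University Press, 2011.

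\bibitem{KKLLSW} B. Kielak, D. Kr\'al', A. Lamaison, H. Liu, X. Shu and Z. Wu. Solution of uniform Tur\'an's tetrahedron problem. arXiv:2609.08336.

\bibitem{Lamaison} A. Lamaison. Palettes determine uniform Tur\'an density. arXiv:2408.09643.

\bibitem{LP} G. Last and M. Penrose. \emph{Lectures on the Poisson Process}. Cambridge University Press, 2018.

\bibitem{LSWZ} H. Lin, G. Sun, G. Wang and W. Zhou. Uniform Tur\'an densities of $k$-uniform hypergraphs. arXiv:2605.15105.

\bibitem{LWZ} H. Lin, G. Wang and W. Zhou. The minimum positive uniform Tur\'an density in uniformly dense $k$-uniform hypergraphs. arXiv:2305.01305.

\bibitem{LS} P.-S. Loh and B. Sudakov. Independent transversals in locally sparse graphs. \emph{J. Combin. Theory Ser. B}, 97, 2007.

\bibitem{LuSz} L. Lu and L. Sz\'ekely. Using Lov\'asz local lemma in the space of random injections. \emph{Electron. J. Combin.}, 14, 2007.

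\bibitem{Reiher} C. Reiher. Extremal problems in uniformly dense hypergraphs. \emph{European J. Combin.}, 88, 2020.

\bibitem{RRS-zero} C. Reiher, V. R\"odl and M. Schacht. Hypergraphs with vanishing Tur\'an density in uniformly dense hypergraphs. \emph{J. London Math. Soc.}, 97, 2018.

\bibitem{RRS-Mantel} C. Reiher, V. R\"odl and M. Schacht. On a generalisation of Mantel's theorem to uniformly dense hypergraphs. \emph{Int. Math. Res. Not.}, 2018.

\bibitem{RRS-K4} C. Reiher, V. R\"odl and M. Schacht. On a Tur\'an problem in weakly quasirandom 3-uniform hypergraphs. \emph{J. Eur. Math. Soc.}, 20, 2018.

\bibitem{Rodl} V. R\"odl. On universality of graphs with uniformly distributed edges. \emph{Discrete Math.}, 59, 1986.

\bibitem{Rosenfeld} M. Rosenfeld. Another approach to non-repetitive colorings of graphs of bounded degree. \emph{Electron. J. Combin.}, 27, 2020.

\bibitem{Turan} P. Tur\'an. On an extremal problem in graph theory (in Hungarian). \emph{Mat. Fiz. Lapok}, 48, 1941.

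\bibitem{WW} I. M. Wanless and D. R. Wood. A general framework for hypergraph coloring. \emph{SIAM J. Discrete Math.}, 36, 2022.

\end{thebibliography}

\end{document}
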